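\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\xf}{\xi_{\mathrm f}}
\newcommand{\xc}{\xi_{\mathrm c}}

\title{A Square Root Threshold for Exactly Colored Complete Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How large can an $r$-edge-colored complete graph be if every $q+1$ of its vertices span all $r$ colors? For $r\le q$ an affine plane of order $q$ gives an example on $q^2$ vertices, and Erd\H{o}s and Gy\'arf\'as conjectured that $q^2$ cannot be exceeded when $r=q\ge3$. We determine, up to logarithmic factors, how many colors can be dropped before this bound fails. For all large $q$ it holds whenever $r\ge q-\gamma\sqrt q$, where $\gamma>0$ is a constant. If $q$ is a large square of a prime power, then it fails for $r\le q-\sqrt q(\log q)^6$. We also settle the case of equality for large $q$ and $r\ge q-\gamma q^{1/8}$: an example on $q^2$ vertices exists if and only if there is a projective plane of order $q$.
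\end{abstract}

\section{Introduction}
Let $q\ge r\ge2$ be integers. An edge-colored graph is exactly $r$-colored if precisely $r$ colors appear on it. Call an $r$-coloring of the edges of $K_n$ \emph{$q$-colorful} if every complete subgraph on $q+1$ vertices is exactly $r$-colored, and let $N(r,q)$ be the largest $n$ for which there is such a coloring. These colorings are a key ingredient in the proof by Ran\dj elovi\'c \cite{Ran} that Erickson's conjecture \cite{Eri} on exactly colored infinite subgraphs has at most finitely many exceptions. There they are obtained by coloring at random \cite[Lemma 7]{Ran}, which gives nothing when $q$ is close to $r$. The number $N(r,q)+1$ is the set-coloring Ramsey number $R(q+1;r,r-1)$, studied by Erd\H{o}s and Szemer\'edi \cite{ES}, by Alon, Erd\H{o}s, Gunderson and Molloy \cite{AEGM} and by Conlon et al.\ \cite{CFH}.

For $q$ close to $r$ the standard example is geometric. Color each pair of points of an affine plane of order $q$ by its direction. Any $q+1$ points determine all $q+1$ directions, so by merging colors we get $N(r,q)\ge q^2$. With $q+1$ colors Tur\'an's theorem shows that $q^2$ is optimal, but with $q$ or fewer colors it gives no bound at all. Erd\H{o}s and Gy\'arf\'as \cite{EG} conjectured that $N(r,r)\le r^2$ for all $r\ge3$. They proved this for $r=3,4$, the first case being due also to Chung and Liu \cite{CL}. Xia and Szeider \cite{XS} recently settled $r=5$ with a computer search.

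Our aim is to find the whole range of $r$ in which the bound $q^2$ is valid for large $q$, and to decide when it is attained. The second question uses a classical result. A \emph{net} of order $q$ and deficiency $d$ consists of $q+1-d$ partitions of a set of $q^2$ points into sets of size $q$, such that sets from different partitions meet in exactly one point.

\begin{thm}[Bruck \cite{Bruck63}]\label{bruck}
If $q\ge d^4$, then every net of order $q$ and deficiency $d$ extends to an affine plane of order $q$.
\end{thm}

The work divides into an upper bound and a construction. The upper bound reduces to the following statement about a single color class.

\begin{thm}\label{graph}
There is an $\eps>0$ such that the following holds for large enough $q$. Let $G$ be a graph on $n\le2q^2$ vertices in which every vertex set $U$ spans
\begin{itemize}
\item[(i)] at least $(q-\sqrt q)(|U|-q)$ non-edges, and
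\item[(ii)] at most $(1+\eps)q|U|/2$ edges.
\end{itemize}
Then either $\alpha(G)>n/q$, or $V(G)$ can be partitioned into cliques of size $q$.
\end{thm}

The construction adds one vertex to the affine plane, using a partition of the projective plane into Baer subplanes.

\begin{thm}\label{construction}
If $q$ is a large enough square of a prime power and $2\le r\le q-\sqrt q(\log q)^6$, then $K_{q^2+1}$ has a $q$-colorful $r$-coloring.
\end{thm}

Together they give the main result.

\begin{thm}\label{main}
There is a $\gamma>0$ such that the following hold for large enough $q$ and $2\le r\le q$.
\begin{itemize}
\item[(a)] If $r\ge q-\gamma\sqrt q$, then $N(r,q)\le q^2$, with equality when $q$ is a prime power.
\item[(b)] If $r\ge q-\gamma q^{1/8}$, then $N(r,q)=q^2$ if and only if a projective plane of order $q$ exists.
\item[(c)] If $r\le q-\sqrt q(\log q)^6$ and $q$ is the square of a prime power, then $N(r,q)>q^2$.
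\end{itemize}
\end{thm}

The endpoint $r=q$ of (a) is the conjecture of Erd\H{o}s and Gy\'arf\'as for large $r$. By (c), the exponent $1/2$ in (a) is best possible.

Theorems \ref{graph} and \ref{construction} are proved in Sections 2 and 3, and Theorem \ref{main} is deduced in Section 4. We write $\alpha(G)$ for the independence number and $N[v]$ for the closed neighborhood of $v$. Logarithms are natural. The Caro--Wei bound $\alpha(G)\ge\sum_v1/|N[v]|$ and the inequalities of Chernoff and Azuma can be found in \cite{AS}.

\section{Proof of Theorem \ref{graph}}

We will repeatedly remove near-cliques of size about $q$ that send few edges to the rest of the graph. In the part that remains, the Caro--Wei bound can be improved. We take a random independent set there and go back through the near-cliques in reverse order, adding one vertex from almost every one. This suffices unless the near-cliques are too large on average. In that case they contain many non-edges by (i), and we start from a random family of non-edges instead. The division into dense and sparse parts is in the spirit of Reed \cite{Reed}. For other refinements of the Caro--Wei bound see Kelly and Postle \cite{KP}.

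Let $\xc>0$ be a sufficiently small absolute constant, and put $\xf=\xc^{101}$ and $\eps=\xf^{120}$. The subscripts stand for coarse and fine. Let $q$ be large, let $\lambda=q-\sqrt q$ and let $G$ be as in the theorem. In this section $\xi$ always denotes $\xc$ or $\xf$, and $\eta=\xi^{20}$.

Let $F$ be an induced subgraph of $G$. Taking neighborhoods in $F$, put
\[
K(v)=\{u\in N[v]:\ |N[u]\,\triangle\,N[v]|\le\eta q\}.
\]
We call $v$ \emph{$\xi$-tight} in $F$ if $|N[v]|\le(1+\eta)q$ and $|K(v)|\ge(1-\eta)q$.

\begin{lem}\label{greedy}
Suppose that $F$ has $m$ vertices, of which $m_\xi$ are not $\xi$-tight. Let $S$ contain each vertex of $F$ independently with probability $1/(\xf^2q)$. Then
\[
q\,\E\,\alpha(F[S])\ge(1-3\eps)m+\xi^{100}m_\xi .
\]
\end{lem}
\begin{proof}
Put $h=\xf^{-2}$. Give the vertices independent uniform labels in $[0,1]$, let $S$ consist of those with label at most $h/q$, and build an independent set $I\subset S$ greedily in increasing order of labels. Write $D_v=|N[v]|$ and call $v$ \emph{regular} if $|D_v-q|\le\eta q/4$. Let $T$ be the sum of $D_v+q$ over the irregular vertices. Let $P$ be the number of ordered triples $(v,u,z)$ of regular vertices that form an induced path with middle vertex $u$.

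If $v\in S$ has the least label in $N[v]$, then $v\in I$. This has probability
\[
\int_0^{h/q}(1-x)^{D_v-1}dx\ \ge\ \frac1{\max(D_v,q/4)}-\frac{4e^{-h/4}}q .
\]
We have $1/D=2/q-D/q^2+(D-q)^2/(Dq^2)$. Hence $1/\max(D_v,q/4)$ is at least $2/q-D_v/q^2$, and for irregular $v$ it is larger by at least $(\eta/9)^2(D_v+q)/q^2$. Using (ii) and $4e^{-h/4}\le\eps$, these events contribute at least $(1-3\eps)m/q+\eta^2T/(81q^2)$ to $\E|I|$.

For a triple counted by $P$, consider the event that the labels of $z,u,v$ are increasing and below $1/q$, while all other labels in $N[v]\cup N[u]\cup N[z]$ are above $1/q$. It has probability at least $1/(400q^3)$, and it implies $z\in I$, $u\notin I$ and $v\in I$. For fixed $v$ these events are disjoint from one another and from the previous event. Therefore
\begin{equation}\label{eq:greedy}
q\,\E|I|\ge(1-3\eps)m+\frac{\eta^2T}{81q}+\frac P{400q^2}.
\end{equation}

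At most $T/q$ vertices are irregular. A regular vertex $v$ that is not tight has at least $3\eta q/4$ neighbors $u\notin K(v)$. At most $T$ of these pairs $(v,u)$ have $u$ irregular. If $u$ is regular, then $|N[u]\setminus N[v]|\ge\eta q/4$, so the pair extends to at least $\eta q/4$ induced paths $(v,u,z)$. In total, at most $2qT$ of these paths have $z$ irregular. It follows that $m_\xi=O(\eta^{-2}(T/q+P/q^2))$ with an absolute implied constant. Since $\eta$ is small, the last two terms of (\ref{eq:greedy}) add up to at least $\eta^5m_\xi$.
\end{proof}

A \emph{$\xi$-cluster} of $F$ is a vertex set $C$ with a subset $K$, its \emph{kernel}, such that
\begin{itemize}
\item[(C1)] $|K|\ge(1-\eta)q$ and each vertex of $K$ has at most $3\eta q$ neighbors in $F-K$;
\item[(C2)] $C$ spans at most $\eta q^2$ non-edges and each vertex lies in at most $2\xi q$ of them;
\item[(C3)] each vertex of $F-C$ has more than $\xi q$ non-neighbors in $K$.
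\end{itemize}

\begin{lem}\label{tight}
Let $v$ be $\xi$-tight in $F$ and let $C(v)$ be the set of vertices of $F$ with at most $\xi q$ non-neighbors in $K(v)$. Then $C(v)$ is a $\xi$-cluster of $F$ with kernel $K(v)$.
\end{lem}
\begin{proof}
Write $K=K(v)$. Each vertex of $K$ has at most $\eta q$ non-neighbors in $K$, and at most $\eta q+|N[v]\setminus K|\le3\eta q$ neighbors outside $K$. Counting the edges that leave $K$ gives $|C(v)\setminus K|\le4\eta q$. So each vertex of $C(v)$ has at most $\xi q+4\eta q\le2\xi q$ non-neighbors in $C(v)$, and there are at most $\eta q|K|/2+8\eta\xi q^2\le\eta q^2$ non-edges. Property (C3) holds by definition.
\end{proof}

For a cluster $C$ let $a$ be its number of non-edges and put $b=a+\lambda(q-|C|)$. Thus $b$ is the slack in (i) for $U=C$, and $0\le b\le2\eta q^2$. Put $w=(a+b)/q^2\le3\eta$.

\begin{lem}\label{capacity}
If $(w+1/q)^{1/5}\le\theta\le1/3$, then at most $2b/(\theta q)$ vertices of $G-C$ have $\theta q$ or more neighbors in $C$.
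\end{lem}
\begin{proof}
Let $X$ be a set of such vertices with $|X|\le\theta q/2$. Applying (i) to $C\cup X$ gives
\[
\lambda(|C|+|X|-q)\le a+|X|(|C|-\theta q)+|X|^2/2 .
\]
Since $b\ge0$ we have $|C|-\lambda\le a/\lambda+\sqrt q\le\theta q/4$, and so $|X|\theta q/2\le b$. Finally $2b/(\theta q)\le2\theta^4q<\lfloor\theta q/2\rfloor$, so the restriction on $|X|$ can be dropped.
\end{proof}

A \emph{peeling} is a sequence $C_1,\ldots,C_g$ in which $C_i$ is a $\xi_i$-cluster of $G-(C_1\cup\cdots\cup C_{i-1})$ and $\xi_1\le\cdots\le\xi_g$. Note that $g\le3q$. We write $K_i,a_i,b_i$ for the data of $C_i$, and $Z$ for the set of vertices in no $C_i$. A non-edge inside some $C_j$ is \emph{clean} if each of its ends has fewer than $q/3$ neighbors in every other $C_i$. A \emph{seed} is a single vertex of $Z$ or a clean non-edge.

Suppose that each seed $o$ is selected independently with some probability $\pi_o$. Put $\pi(z)=\sum_{o\ni z}\pi_o$, and call a vertex $y$ \emph{heavy} if $\sum_{z\in N(y)}\pi(z)>100$.

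\begin{lem}\label{reps}
Suppose that $\pi(z)\le1/(\xi_i^2q)$ for all $z$ and $i$, and that the kernels contain $H$ heavy vertices in total. After selecting the seeds we can choose a random independent set $R$, consisting of at most one vertex from each $C_i$, such that the vertex chosen from $C_i$ has no neighbor in a selected seed outside $C_i$, and
\[
\E|R|\ge\frac{n-|Z|}q+\frac1{q^2}\sum_i(0.99b_i-3a_i)-\frac{7H}q-q^{-8}.
\]
\end{lem}
\begin{proof}
Take $i=g,g-1,\ldots,1$ in turn. A vertex of $K_i$ is \emph{available} if it has no neighbor in a selected seed outside $C_i$ or among the vertices already put in $R$. If at least $\xi_i^2q$ vertices are available, put a uniformly random one in $R$. Otherwise say that $C_i$ \emph{fails}.

Fix $i$ and drop it from the notation. Let $H'$ be the number of heavy vertices in $K$. We claim that
\begin{equation}\label{eq:fail}
\mathbb P(C\text{ fails})\le w/100+7H'/q+q^{-10}.
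\end{equation}
The lemma follows by summing over $i$, because $1=|C|/q+(b-a)/(\lambda q)\ge|C|/q+(b-2a)/q^2$.

An \emph{object} is a seed outside $C$ or a vertex of some $K_j$ with $j>i$. It \emph{occurs} if it is selected or put in $R$, respectively. Conditionally on all earlier choices, an object of the second kind occurs with probability at most $1/(\xi^2q)$. Put $\theta=(w+1/q)^{1/5}\le2\xi^4$. An object is \emph{large} if it contains a vertex with at least $\theta q$ neighbors in $C$, and \emph{small} otherwise. By Lemma \ref{capacity}, the probability bounds of the large objects sum to at most
\[
\rho=\frac{2wq}\theta\cdot\frac2{\xi^2q}\le\frac{4w^{4/5}}{\xi^2}.
\]
Here $\rho\le\xi$ and $\rho^2\le w/200$. In particular, two large objects occur with probability at most $w/200$.

Suppose that at most one large object occurs. Let $W$ be the set of vertices of $K$ that are not heavy and have no neighbor in that object. By (C3) and the definition of a clean non-edge, $|W|\ge\xi q/2$ unless either $H'\ge q/5$, or $H'\ge\xi q/2$ and a large object occurs. These exceptions have probability at most $5H'/q+2\rho H'/(\xi q)\le7H'/q$.

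We now use the following form of the bounded differences inequality (see \cite{War}). If $f$ is a function of independent Bernoulli variables with means $\pi_o$, and changing variable $o$ changes $f$ by at most $c_o$, then
\[
\mathbb P(f\le\E f-s)\le\exp\left(-\frac{s^2}{2\sum\pi_oc_o^2+2s\max c_o}\right).
\]
Fix a possible value of $W$ with $|W|\ge\xi q/2$, and let $f$ count its vertices with no neighbor in a selected small seed. Then $\E f\ge e^{-200}|W|$, $c_o\le2\theta q$ and $\sum\pi_oc_o\le100|W|$. As $\xi$ is small, we get $f\ge\E f/2\ge2\xi^2q$ except with probability at most $e^{-\xi^2/(2\theta)}$. This event depends only on the small seeds. Summing over the large object that occurs, if any, the total probability of an exception is at most $(1+\rho)e^{-\xi^2/(2\theta)}$.

Lastly, for $j>i$ let $X_j$ be the number of neighbors in $K$ of the vertex chosen from $K_j$, if it exists and is small, and let $X_j=0$ otherwise. Then $0\le X_j\le\theta q$. The conditional mean of $X_j$ is at most $e(K,K_j)/(\xi^2q)$, and these bounds sum to at most $4\xi^{18}q$ by (C1). Since $e^x\le1+2x$ on $[0,1]$, we have $\E\exp(\sum X_j/(\theta q))\le\exp(8\xi^{18}/\theta)$. So $\sum X_j\le\xi^2q$ except with probability at most $e^{-\xi^2/(2\theta)}$.

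Outside all these exceptions at least $\xi^2q$ vertices are available. Since $e^{-\xi^2/(2\theta)}\le\exp(-\theta^{-1/2}/3)\le\theta^{60}=(w+1/q)^{12}$, we obtain (\ref{eq:fail}).
\end{proof}

\begin{lem}\label{nonedges}
For every peeling,
\[
\alpha(G)\ge\frac{n-|Z|}q+\frac1{10^4q^2}\sum_i\frac{a_i}{\xi_i}-q^{-8}.
\]
\end{lem}
\begin{proof}
Let $\kappa=10^{-3}$. Select each clean non-edge of $C_i$ with probability $\kappa/(\xi_iq^2)$, and select no vertex of $Z$. By (C2) we have $\pi(z)\le2\kappa/q$. Let $\mu=\sum\pi_o$, so that $\sum_z\pi(z)=2\mu$. By Lemma \ref{capacity} with $\theta=1/3$, the non-edges inside clusters that are not clean are covered by at most $6\sum b_i/q$ vertices. Hence
\begin{equation}\label{eq:mu}
\mu\ge\frac\kappa{q^2}\sum_i\left(\frac{a_i}{\xi_i}-12b_i\right).
\end{equation}

By (ii) every subgraph of $G$ has a vertex of degree at most $2q$, so $G$ has an orientation with all out-degrees at most $2q$. Splitting the edges at the heavy kernel vertices according to their orientation gives $100H\le4\kappa H+4q\mu$. Thus $7H/q\le0.3\mu$. In the same way, the expected number of pairs of selected seeds joined by an edge is at most $\sum_{zz'\in E(G)}\pi(z)\pi(z')\le8\kappa\mu$. By (C2), the expected number of pairs of selected seeds in a common cluster is at most $\kappa\mu$.

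Discard one seed from each pair of either type. On average at least $0.99\mu$ seeds remain. Take $R$ from Lemma \ref{reps}, and in each cluster with a remaining seed use the two ends of that seed in place of the vertex of $R$. The resulting set is independent and has expected size at least
\[
\frac{n-|Z|}q+\frac1{q^2}\sum_i(0.99b_i-3a_i)+\frac\mu2-q^{-8}.
\]
The lemma now follows from (\ref{eq:mu}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Suppose that $\alpha(G)\le n/q$. As long as the remaining graph has a $\xf$-tight vertex, remove the cluster given by Lemma \ref{tight}. We obtain a peeling $C_1,\ldots,C_g$ such that $F=G[Z]$ has no $\xf$-tight vertex. Let $A=\sum a_i$, and let $m$ be the number of vertices that are not $\xc$-tight in $F$.

Select each vertex of $Z$ with probability $1/(\xf^2q)$, select no non-edge, and call the selected set $S$. By (C1) no kernel vertex is heavy. The set $R$ of Lemma \ref{reps} can be added to any independent subset of $S$. Averaging the two cases of Lemma \ref{greedy} gives
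\[
q\,\E\,\alpha(F[S])\ge|Z|+\tfrac14\xf^{100}|Z|+\tfrac12\xc^{100}m,
\]
and so our assumption implies that
\begin{equation}\label{eq:first}
\tfrac14\xf^{100}|Z|+\tfrac12\xc^{100}m+\frac1{2q}\sum_{i\le g}b_i\le\frac{3A}q+q^{-7}.
\end{equation}

Next we extend the peeling with $\xi=\xc$. Choose a maximal family of $\xc$-tight vertices $v_1,v_2,\ldots$ of $F$ whose sets $K(v_j)$ are disjoint. By (C1), $K(v_j)$ is disjoint from $C(v_l)$ for $l\ne j$. So the sets $C(v_j)\setminus\bigcup_{l<j}C(v_l)$, with kernels $K(v_j)$, continue the peeling. If $v$ is any $\xc$-tight vertex, then $K(v)$ meets some $K(v_j)$. This gives $|N[v]\,\triangle\,N[v_j]|\le2\eta q$, and hence $v\in C(v_j)$. The longer peeling therefore leaves at most $m$ vertices uncovered. Lemma \ref{nonedges} and (\ref{eq:first}) now yield
\[
\frac A{10^4\xc^{101}}\le qm+q^{-6}\le\frac{6A+2q^{-6}}{\xc^{100}}+q^{-6}.
\]
As $\xc$ is small and $A$ is an integer, $A=0$. Then (\ref{eq:first}) shows that $Z$ is empty and that each $b_i=\lambda(q-|C_i|)$ is zero. So the $C_i$ are cliques of size $q$ that partition $V(G)$.
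\end{proof}

\section{Proof of Theorem \ref{construction}}

We start from the affine plane with its coloring by directions, and set aside a small number of directions as spare. The new vertex is joined in color $j$ to a Baer subplane, which meets every line of every other direction. This deals with the collinear sets that miss color $j$. We then recolor at random the pairs on the spare lines and on a few other lines, so that every large set missing color $j$ is collinear inside a region containing that subplane.

Let $q=p^2$ be large and put
\[
L=\log q,\qquad k=\sqrt q\,L,\qquad\pi=k/q,\qquad M=10L^2,
\]
so that $\pi/M=1/(10k)$. Points and lines are those of the affine plane over $\mathbb F_q$ unless stated otherwise. A \emph{$j$-line} is a line with direction $j$.

\begin{lem}\label{baer}
There are a set $J$ of $q-p$ directions and disjoint point sets $B_j$, $j\in J$, with the following properties. The set $B_j$ meets every line whose direction is not $j$, and it is covered by $p+1$ $j$-lines, which we call special. Every point lies on at most $2(p+1)$ special lines.
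\end{lem}
\begin{proof}
We use the cyclic model of the projective plane over $\mathbb F_q$. Its points form the group $\mathbb Z_{q^2+q+1}$ and its lines are the translates of a perfect difference set $D$. The $q-p+1$ cosets of the subgroup $B$ of order $q+p+1$ are subplanes of order $p$, and every projective line meets each of them in $1$ or $p+1$ points \cite{Bruck60}. Take $D$ as the line at infinity. Since $|D|=q+1$, exactly $q-p$ cosets meet $D$ in a single point. Let $J$ be the set of these points and put $B_j=(j+B)\setminus\{j\}$. The special $j$-lines are the lines of the subplane $j+B$ through $j$.

Only the last assertion remains. A point $z$ lies on a special $j$-line exactly when $z-j$ lies on one of the $p+1$ lines of $B$ through $0$. The set $z-D$ meets any projective line $g+D$ in at most two points, because the equation $d+d'=z-g$ determines the unordered pair $d,d'\in D$. So there are at most $2(p+1)$ such $j$.
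\end{proof}

\begin{lem}\label{spare}
There is a set $A$ of $t$ directions, where $\frac12\sqrt qL^5\le t\le2\sqrt qL^5$, such that for every line $\ell$ and distinct points $z,z'\notin\ell$, at most $40t^2/q$ points $y\in\ell$ have the directions of both $zy$ and $z'y$ in $A$.
\end{lem}
\begin{proof}
Put each direction in $A$ independently with probability $L^5/\sqrt q$. Given $\ell,z,z'$, the two directions coincide for at most one $y$. The other pairs of directions form a multigraph of maximum degree two, which splits into three matchings. By Chernoff's inequality each matching has at most $3L^{10}$ pairs inside $A$, except with probability $e^{-\Omega(L^{10})}$. A union bound and the concentration of $|A|$ finish the proof.
\end{proof}

Fix such an $A$, and call a pair of points \emph{spare} if its direction is in $A$. Our colors are the elements of $J\setminus A$. There are at least $q-\sqrt qL^6$ of them.

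Declare each line \emph{open} independently with probability $\pi$, and \emph{closed} otherwise. Let $U_j$ be the union of the open $j$-lines and the special $j$-lines. Color $j$ \emph{wants} a pair of points if the pair lies in $U_j$, its direction is not $j$, and at least one of its points is on an open $j$-line. For a fixed pair these events are independent for different $j$, and by Lemma \ref{baer} their probabilities sum to at most $q\pi^2+8(p+1)\pi\le2L^2$. Hence with probability $1-o(1)$,
\begin{equation}\label{eq:want}
\text{no pair is wanted by more than $M/2$ colors.}
\end{equation}

Each color $j$ tosses three coins for each pair $e$, with success probabilities $1/M$, $1/M$ and $1/2$. It \emph{claims} $e$ in the following cases:
\begin{itemize}
\item[(1)] $j$ wants $e$, the pair $e$ is spare, and the first coin succeeds;
\item[(2)] $j$ wants $e$, the line through $e$ is open, and the second coin succeeds;
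\item[(3)] $e$ lies on an open $j$-line and the third coin succeeds.
\end{itemize}
Given open lines satisfying (\ref{eq:want}), the probabilities with which the different colors claim a pair sum to at most $1$. We may therefore couple the coins of the different colors, separately for each pair, so that no pair is claimed by two colors when (\ref{eq:want}) holds. For each fixed color the coins are still mutually independent, and independent of the open lines.

In the next three lemmas we fix a color $j$, and \emph{with high probability} means with probability $1-o(1/q)$. Let $\Sigma$ be the graph of all spare pairs in the plane whose first coin succeeds, whether or not they are wanted.

\begin{lem}\label{expand}
There is an absolute constant $0<c_0<1$ such that the following holds with high probability. For every line $\ell$ with direction other than $j$ and every point set $H$ disjoint from $\ell$, at least $\min(2|H|,c_0k)$ points of $\ell$ lie on an open $j$-line and have a $\Sigma$-neighbor in $H$.
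\end{lem}
\begin{proof}
Suppose first that $1\le h=|H|\le k/L^2$. For $y\in\ell$ let $n_y$ be the number of spare pairs from $y$ to $H$. Then $\sum n_y\ge h(t-1)$, and Lemma \ref{spare} shows that $\nu=\sum n_y^2/\sum n_y$ is $O(1+ht/q)$. The terms with $n_y\le2\nu$ make up at least half of $\sum n_y$, and so
\[
\sum_y\min(n_y,M)=\Omega(\min(ht,Mq)).
\]
The points $y$ have the required property independently, each with probability at least $\pi\min(n_y,M)/(2M)$. So their expected number is $\Omega(\min(hL^4,k))$. By Chernoff's inequality their number is at least half of its mean, except with probability $e^{-\Omega(hL^2)}$. This allows a union bound over the at most $q^{2h+3}$ choices of $\ell$ and $H$. For larger $H$ use a subset of size $\lfloor k/L^2\rfloor$.
\end{proof}

Put $\sigma=c_0/10$ and let $\delta>0$ be a constant that is sufficiently small in terms of $\sigma$. The next lemma uses the method of Kleitman and Winston \cite{KW}. The idea of following a count of independent sets by a random choice of vertices goes back to Alon and R\"odl \cite{AR}.

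\begin{lem}\label{containers}
With high probability there is a family $\mathcal Y$, determined by $\Sigma$, of $e^{O(k/L^2)}$ sets of size at most $(1+2\delta)q$ such that every independent set of $\Sigma$ lies in a member of $\mathcal Y$.
\end{lem}
\begin{proof}
Each direction partitions the plane into $q$ lines. By convexity, a set of $u\ge(1+\delta)q$ points contains at least $tu(u/q-1)/2\ge\delta tu^2/(4q)$ spare pairs. So it spans at least $\beta u^2/2$ edges of $\Sigma$, where $\beta=\delta t/(4qM)$, except with probability $e^{-\Omega(tu/M)}$. There are at most $q^{2u}$ sets of size $u$, so with high probability this holds for all such sets.

Given an independent set $I$, start with the whole plane. While at least $(1+\delta)q$ points remain, take a point of maximum degree in the remaining graph, breaking ties in a fixed order. If it is in $I$, record it and delete it together with its neighbors. Otherwise just delete it. Each recorded point shrinks the remaining set by a factor of at most $1-\beta$, so at most $f=\lceil2L/\beta\rceil=O(k/L^3)$ points are recorded. The recorded points determine the final set, and these two sets together cover $I$. This gives at most $(q^2+1)^f$ sets of size at most $(1+\delta)q+f$.
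\end{proof}

Call a point set \emph{admissible} if it lies on the open $j$-lines, has at most $10L$ points on each of them, and contains no pair claimed by $j$ under rule (2) or (3). This notion does not involve the first coins.

\begin{lem}\label{fixed}
Let $Y$ be a fixed set of at most $(1+2\delta)q$ points. With probability $1-e^{-\Omega(k/L)}$, every admissible $I\subset Y$ with $|I|\ge(1-\delta)k$ has all but at most $3\sigma k$ of its points on one line with direction other than $j$.
\end{lem}
\begin{proof}
For $W\subset Y$ let $m(W)$ be the number of points of $W$ that share their $j$-line with another point of $W$. The largest size of an admissible subset of $W$ on a given $j$-line is a random variable in $[0,10L]$, and these variables are independent for different $j$-lines. If the line contains $y$ points of $W$, then the mean is at most $\pi y$. If $y\ge2$, then by considering $\lfloor y/2\rfloor$ disjoint pairs the mean is at most $5\pi y/6$. Chernoff's inequality shows that for fixed $W$, with probability $1-e^{-\Omega(k/L)}$, every admissible $I$ satisfies
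\begin{equation}\label{eq:W}
|I\cap W|\le\pi\bigl(|W|-m(W)/6\bigr)+\delta k/2 .
\end{equation}

If some line $\ell$ with direction other than $j$ contains $(1-\sigma)q$ or more points of $Y$, then (\ref{eq:W}) for $W=Y\setminus\ell$ gives the conclusion. If $|Y|-m(Y)/6\le(1-2\delta)q$, then (\ref{eq:W}) for $W=Y$ shows that there is no $I$ to consider. We assume that neither holds, and show that again there is no such $I$.

Let $Y_1$ be the set of points of $Y$ that are alone on their $j$-line, and let $Y^*\subset Y_1$ consist of those on open $j$-lines. We have $m(Y)\le24\delta q$ and $(1-22\delta)q\le|Y_1|\le q$. By (\ref{eq:W}) for $W=Y\setminus Y_1$, it suffices to rule out an admissible $T\subset Y^*$ with $|T|\ge(1-22\delta)k$. Except with probability $e^{-\Omega(k)}$ we have $|Y^*|\le(1+\delta)k$. So we may condition on $s=|Y^*|$, where $(1-22\delta)k\le s\le(1+\delta)k$, and then $Y^*$ is a uniformly random $s$-subset of $Y_1$. For $T\subset Y_1$ define
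\[
\Phi(T)=\sum_{\ell}\min\left(\binom{|T\cap\ell|}2,M\right),
\]
where the sum is over all lines. Deleting a point of $T$ lowers $\Phi$ by between $0$ and $|T|$.

Call a line \emph{rich} if it contains more than $\sqrt q/\sigma$ points of $Y_1$. Two lines share at most one point, so there are at most $2\sigma\sqrt q$ rich lines, and they have at most $(1+2\sigma^2)q$ incidences with $Y_1$. Each contains at most $(1-\sigma)q$ points of $Y_1$. Hence at most $(1-\sigma)(1+2\sigma^2)q^2/2$ pairs of $Y_1$ lie on rich lines, and at least $\sigma q^2/4$ do not. Each of the latter lies in $Y^*$ with probability at least $s^2/(2q^2)$. Given that it does, Markov's inequality shows that with probability at least $1/2$ its line has at most $5L/\sigma$ points of $Y^*$. Such a line contributes at least $\sigma^2/2$ to $\Phi(Y^*)$ for each of its pairs. Thus $\E\Phi(Y^*)\ge\sigma^3s^2/32$. By Azuma's inequality, $\Phi(Y^*)\ge\sigma^3k^2/100$ except with probability $e^{-\Omega(k)}$.

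Fix such a $Y^*$. There are at most $e^{\sqrt\delta k}$ subsets $T\subset Y^*$ of size at least $(1-22\delta)k$, and each has $\Phi(T)\ge\sigma^3k^2/200$. All pairs of $T$ are wanted by $j$. We have not yet looked at the second coins, or at which lines of the other directions are open. So the probability that no pair of $T$ is claimed under rule (2) is at most
\[
\exp\left(-\frac{\pi\Phi(T)}{2M}\right)\le\exp\left(-\frac{\sigma^3k}{4000}\right).
\]
A union bound over $T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
Fix a color $j$ and let $k_j$ be the number of $j$-lines in $U_j$. With high probability there are at least $(1-\delta)k$ open $j$-lines. By the usual bound on the independence number of a random graph, with high probability any set of more than $10L$ points on an open $j$-line contains a pair claimed by $j$. The family $\mathcal Y$ depends only on the first coins, so with high probability the conclusion of Lemma \ref{fixed} holds for all its members. We can thus fix an outcome in which (\ref{eq:want}) holds and these statements, together with Lemmas \ref{expand} and \ref{containers}, hold for every color.

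Give color $j$ to the pairs on closed $j$-lines and to the pairs claimed by $j$. Add a new vertex $\infty$ and join it to $B_j$ in color $j$. No pair has received two colors. Color the remaining pairs arbitrarily.

Suppose that a set $X$ of $q+1$ vertices spans no edge of color $j$, and let $I=X\cap U_j$. The set $X$ has at most one point on each closed $j$-line, so $|I|\ge k_j$, and if equality holds then $\infty\in X$. Let $I'$ be the part of $I$ on the open $j$-lines. Its size is at least the number of open $j$-lines, so $|I'|\ge(1-\delta)k$. It is admissible, and by rule (1) it is independent in $\Sigma$. By Lemmas \ref{containers} and \ref{fixed} there is a line $\ell$ with direction other than $j$ such that $H=I\setminus\ell$ has at most $3\sigma k+p+1<c_0k$ points.

If $H$ were non-empty, Lemma \ref{expand} and rule (1) would give more than $|H|$ points of $\ell\cap U_j$ joined to $H$ in color $j$. As $|\ell\cap U_j|=k_j$, this would force $|I|<k_j$. Hence $I=\ell\cap U_j$ and $\infty\in X$. But $\ell$ contains a point of $B_j\subset U_j$, and this point is joined to $\infty$ in color $j$, a contradiction.

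So the coloring is $q$-colorful and uses at least $q-\sqrt qL^6$ colors. Merging colors gives the theorem.
\end{proof}

\section{Proof of Theorem \ref{main} and Conclusion}

Part (c) is Theorem \ref{construction}. A projective plane of order $q$ exists exactly when an affine plane does, and the example in the introduction then gives $N(r,q)\ge q^2$. It remains to prove the upper bound in (a) and the forward implication in (b).

Let $\eps$ be as in Theorem \ref{graph} and let $\gamma$ be small in terms of $\eps$. Put $t=q+1-r$, so that $1\le t\le\gamma\sqrt q+1$. Consider a $q$-colorful $r$-coloring of $K_n$ with $n=q^2$ or $n=q^2+1$. Every color class has independence number at most $q$, so it has at least $|U|-q$ edges inside any set $U$. Since $r-1\ge q-\sqrt q$, every color class satisfies (i).

We now show that few color classes violate (ii). For a color class $G$ put $x_v=|N[v]|-q$ and $B(G)=\sum_vx_v$. The Caro--Wei bound gives
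\[
q\ge\sum_v\frac1{q+x_v}=\frac nq-\frac{B(G)}{q^2}+\frac1{q^2}\sum_v\frac{x_v^2}{q+x_v},
\]
and hence $B(G)\ge\sum_vx_v^2/(q+x_v)\ge0$. Suppose that $G$ violates (ii) on a set $U$ of size $u$. By Tur\'an's theorem each of the other $q-t$ colors has average degree at least $u/q-1$ inside $U$. Therefore
\[
(1+\eps)q<u-1-(q-t)(u/q-1)\le q+ut/q,
\]
so $u\ge\eps q^2/t$. The average of $x_v$ over $U$ is at least $\eps q$, and convexity gives
\[
B(G)\ge\frac{u\eps^2q}2\ge\frac{\eps^3q^3}{2t}.
\]
The sum of $B(G)$ over all colors is $n(n-1-r(q-1))\le2tq^3$. So at most $4t^2/\eps^3$ colors violate (ii), and this is less than $r$.

Each of the other color classes has independence number at most $q\le n/q$. By Theorem \ref{graph} it contains a partition of the vertex set into cliques of size $q$. In particular $q$ divides $n$, so $n\ne q^2+1$. This proves (a).

If $n=q^2$, then these partitions form a net, because cliques of different colors share at most one vertex. Its deficiency is at most $t+4t^2/\eps^3$, which is at most $q^{1/4}$ when $t\le\gamma q^{1/8}+1$. By Theorem \ref{bruck} the net extends to an affine plane of order $q$. This proves (b).\hfill$\square$

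\medskip
The proof also describes the extremal colorings: when $r=q$ and $n=q^2$, all but a bounded number of the color classes contain a parallel class of a single affine plane. By the Bruck--Ryser theorem \cite{BR}, part (b) shows that $N(r,r)<r^2$ for every large $r\equiv1,2\pmod4$ that is not a sum of two squares.

Some questions are left open. Our constants are poor, and we do not settle the conjecture of Erd\H{o}s and Gy\'arf\'as for small $r\ge6$. We do not know whether a logarithmic factor is needed in (c). Finally, the construction depends on Baer subplanes, and for prime $q$ the equality $N(r,q)=q^2$ may well persist far beyond the range in (a).

\end{document}
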